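\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,geometry,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newcommand{\PerfMatch}{\mathrm{PerfMatch}}
\newcommand{\sharpP}{\mathsf{\#P}}
\newcommand{\sd}{\mathbin{\triangle}}
\title{Counting perfect matchings in bipartite graphs\\ that exclude a matching minor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Call a graph \emph{outer-crossing} if it has a drawing in the plane with all crossings on the outer face. For every outer-crossing bipartite graph $H$ with a perfect matching, we compute the permanent in polynomial time on bipartite graphs that exclude $H$ as a matching minor. The problem is $\sharpP$-hard on the outer-crossing graphs themselves, so this settles its complexity on every class of bipartite graphs closed under matching minors.

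Algorithms were previously known when the excluded matching minor is $K_{3,3}$, planar, or single-crossing. Ours rests on a new structure theorem for matching minors, whose proof does not use the structure theorem for ordinary minors.
\end{abstract}

\section{Introduction}

For a graph $G$ with edge weights $w:E(G)\to\mathbb Q$, let $\PerfMatch(G)$ be the sum of $\prod_{e\in M}w(e)$ over the perfect matchings $M$ of $G$. For bipartite $G$, this is the permanent of the biadjacency matrix. It is $\sharpP$-hard to evaluate even for unit weights \cite{Val79}, although it can be approximated for non-negative weights \cite{JSV}. Which zero patterns admit an efficient exact evaluation is a question that goes back to P\'olya.

One line of answers uses graph minors. Polynomial time suffices for planar graphs \cite{Kas} and for graphs of bounded genus \cite{GL,Tes}. Curticapean \cite{Cur} and, independently, Eppstein and Vazirani \cite{EV} treated graphs excluding a single-crossing minor, and \cite{Cur} asked about arbitrary excluded minors. Curticapean and Xia \cite{CX} then proved hardness for $K_8$-minor-free graphs, and Thilikos and Wiederrecht \cite{TW} classified all minor-closed classes.

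For the permanent, however, minors are too coarse: The matrices whose permanent becomes a determinant after sign changes already contain arbitrarily large clique minors \cite{GTW}. The appropriate notion is that of a \emph{matching minor}, obtained from a subgraph whose complement has a perfect matching by repeatedly contracting both edges at a vertex of degree two. Little \cite{Lit} showed that those matrices are the ones excluding $K_{3,3}$ as a matching minor. Their structure was found by Robertson, Seymour and Thomas \cite{RST} and by McCuaig \cite{McC}. Algorithms were later given for an excluded planar matching minor \cite{GKW} and an excluded single-crossing matching minor \cite{GTW}. The latter paper also proved hardness for classes that contain all \emph{shallow vortex matching grids}, and left open all classes in between. We close this gap.

A graph is \emph{outer-crossing} if it is bipartite, has a perfect matching, and can be drawn in the plane with every crossing on the boundary of the unbounded region.

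\begin{thm}\label{thm:main}
For every outer-crossing graph $H$, there is a polynomial-time algorithm that computes $\PerfMatch(G)$ for edge-weighted bipartite graphs $G$ excluding $H$ as a matching minor.
\end{thm}

\begin{thm}\label{thm:dich}
Let $\mathcal C$ be a class of bipartite graphs with perfect matchings that is closed under matching minors. If some outer-crossing graph is missing from $\mathcal C$, then $\PerfMatch$ is computable in polynomial time on $\mathcal C$. Otherwise, counting perfect matchings is $\sharpP$-hard on $\mathcal C$.
\end{thm}

Theorem~\ref{thm:main} covers the tractable classes of \cite{RST,McC,GKW,GTW}. Since matching minors are minors, it also covers the bipartite graphs of \cite{Cur,GL,TW}. Shallow vortex matching grids add crossings along one face of a cylindrical grid and are therefore outer-crossing. The lower bound of \cite{GTW} thus marks the exact border of tractability.

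Our main work is a structure theorem (Theorem~\ref{thm:structure}): Around a large wall, the graph has bounded genus, up to pieces that behave like planar matchgates and a set that every perfect matching leaves only a bounded number of times. The algorithm then replaces pieces by matchgates, as in \cite{Cur}. To prove the structure theorem, we cut a hole into the graph and enlarge it step by step, controlled by the rank of a crossing matrix over $\mathbb F_2$. Societies and transactions come from Robertson and Seymour \cite{RS9}, and cutting along flat strips follows Kawarabayashi, Thomas and Wollan \cite{KTW}. A flat wall theorem for matching minors was proved in \cite{GWflat}; we derive the version we need.

Section~\ref{sec:prelim} collects definitions and black-boxes, and Section~\ref{sec:reroute} develops the rerouting arguments. Sections~\ref{sec:structure} to \ref{sec:hard} prove the three theorems.

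\section{Mise en place}\label{sec:prelim}

Graphs are bipartite, with black and white vertices, and may have parallel edges. We fix $H$ and call a number \emph{bounded} if it is at most a function of $H$. By splitting vertices into trees, we may assume that $H$ has maximum degree three. We may also assume that $G$ has a perfect matching.

\subsection{Matching minors and porosity}

A subgraph is \emph{conformal} if deleting its vertices leaves a graph with a perfect matching. A \emph{bisubdivision} replaces edges by paths of odd length. A graph of maximum degree three is a matching minor of $G$ if and only if $G$ contains a conformal bisubdivision of it, see \cite{LCKM}.

Given a matching $M$, we direct its edges from white to black and all other edges from black to white. The \emph{elementary components} of $G$ are the components formed by the edges that lie in perfect matchings. For perfect $M$, they correspond to the strong components of the digraph obtained by contracting $M$. A graph is \emph{matching covered} if it is connected and each edge lies in a perfect matching.

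Drawings can be \emph{uncrossed} as follows. After bisubdividing, no edge of $M$ is crossed. Replace each crossing of edges $b_1w_1$ and $b_2w_2$ by a new edge $wb\in M$ and edges $b_1w,b_2w,bw_1,bw_2$. The result is a plane graph. A crossing-free subgraph that contains the $M$-edges of its vertices turns into a bisubdivision with the same property.

\begin{thm}[\cite{KK,GKW}]\label{thm:wall}
For every planar matching covered $W$ of maximum degree three and every $q$, there is a $k$ with the following property. Let $M$ be a perfect matching of $G$ and $N\subseteq M$. Suppose that for all $Z\subseteq M$ with $|Z|\le k$, some elementary component $\Gamma_Z$ of $G-V(Z)$ contains more than half of $N$. Then we can find in polynomial time a conformal bisubdivision of $W$ such that, for $|Z|\le q$, each of its subgraphs of treewidth more than $4q+4$ meets $\Gamma_Z$.
\end{thm}
\begin{proof}
The directed grid theorem \cite[Theorem 7.1]{KK}, in its algorithmic form for a given linked set (see \cite{GKKW,KKKX}), yields a cylindrical wall of any prescribed order such that, for $|Z|\le q$, all its concentric cycles avoiding $Z$ lie in $\Gamma_Z$. A sufficiently large wall has $W$ as a matching minor \cite{GKW}. A subgraph of the wall that meets at most $q$ concentric cycles has treewidth at most $4q+4$.
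\end{proof}

Let $\delta(A)$ be the set of edges leaving $A\subseteq V(G)$. The \emph{porosity} of $A$ is the maximum of $|M\cap\delta(A)|$ over perfect matchings $M$. The \emph{imbalance} of $A$ is the absolute difference between its numbers of black and white vertices. We call $A$ \emph{one-sided} if the ends in $A$ of the edges in $\delta(A)$ all have the same color. Part (a) below is a variant of a result in \cite{GKW}.

\begin{lem}\label{lem:por}
Let $A$ have porosity at most $p$.
\begin{enumerate}
\item[(a)] We can compute non-negative integer edge costs, positive on $\delta(A)$, under which all perfect matchings have the same cost, at most $p$.
\item[(b)] A one-sided set of imbalance at most one in $G-A$ has porosity at most $2p+1$ in $G$.
\end{enumerate}
\end{lem}
\begin{proof}
For (a), Egerv\'ary's theorem \cite{LP} gives integers $\pi(v)$ that sum to the porosity, with $\pi(u)+\pi(v)\ge0$ on all edges $uv$ and $\pi(u)+\pi(v)\ge1$ on $\delta(A)$. Take $\pi(u)+\pi(v)$ as the cost. For (b), a perfect matching has at most $p$ edges between the set and $A$. Counting colors leaves room for at most $p+1$ further edges leaving the set.
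\end{proof}

\subsection{Societies}

A \emph{society} $S$ is a graph with a cyclically ordered set of \emph{terminals}, which are vertices of degree one. The other vertices are \emph{ordinary}, and an edge between two terminals is a \emph{chord}. A \emph{matching of $S$} must cover all ordinary vertices and may cover terminals.

Every society comes with a fixed matching $M$. This directs the edges and makes each terminal a source or a sink. Vertices are always deleted together with their $M$-partners, and isolated terminals are discarded. A \emph{route} is a directed walk between terminals, and $S$ is \emph{trim} if every edge lies on a route.

A \emph{linkage} is a set $L$ of disjoint paths between terminals, together with a matching of $S-V(L)$, its \emph{background}. For instance, disjoint directed paths between terminals form a linkage. Each path of $L$ has two alternating matchings, so we obtain matchings $M_1,M_2$ of $S$ with $M_1\sd M_2=L$. The \emph{trace} of $L$ is the graph formed by $(M_1\sd M)\cup(M_2\sd M)$. On components of the trace without terminals, we always reset the background to $M$.

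\begin{fact}\label{fact:euler}
Every vertex of a trace $K$ lies on a route in $K$. If no route in $K$ has exactly one end in a set $I$ of terminals, then no component of $K$ has terminals both inside and outside of $I$.
\end{fact}
\begin{proof}
Each $M_i\sd M$ consists of directed cycles and routes. Identify all terminals or, for the second claim, identify those in $I$ and those outside of $I$. Then $K$ is a union of directed cycles, so its components are strongly connected.
\end{proof}

For disjoint paths $P,Q$ between terminals, let $P\cdot Q\in\mathbb F_2$ be $1$ if their ends interleave and $0$ otherwise.

\begin{defn}
A \emph{witness of rank $r$} is a linkage $P_1,\dots,P_r,Q_1,\dots,Q_r$ for which the matrix $(P_i\cdot Q_j)$ is nonsingular over $\mathbb F_2$. The \emph{rank} of $S$ is the largest rank of a witness. A witness of rank one is a \emph{cross}.
\end{defn}

\subsection{Networks and matchgates}

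A \emph{shore} is a one-sided set of imbalance one whose leaving edges start in the majority color, for example a single vertex. Every matching that covers a shore leaves it exactly once.

A \emph{cell} is a set $Y$ of imbalance zero whose leaving edges are divided into four possibly empty \emph{ports}. The edges of ports $1,3$ have white ends in $Y$, and those of ports $2,4$ have black ends in $Y$. We require that there are no two disjoint paths in $Y$, one joining ports $1,3$ and the other joining ports $2,4$, whose removal leaves $Y$ with a perfect matching.

A \emph{network} of a graph partitions its vertices into \emph{nodes}, which are shores or cells, and the edges between different nodes into \emph{links}. A link joins two shores, or it is a port and joins its cell to one shore. Drawings of a network must respect the cyclic order of ports.

A \emph{layout} of a society is a network drawn without crossings in a disc, in which the terminals are singleton nodes that lie on the boundary in their cyclic order. We also require that no cell is adjacent to a terminal, and that each cell is connected together with its four adjacent shores.

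A \emph{brace} is a matching covered graph in which every shore, or its complement, is a single vertex. A \emph{trisum} glues three graphs along a conformal $4$-cycle and may then delete edges of this cycle. A \emph{conformal cross} over a $4$-cycle $C$ consists of two disjoint paths joining its opposite vertices whose union with $C$ is conformal.

\begin{thm}[\cite{Lit,RST,McC,GW}]\label{thm:brace}
For a brace $B$ with a $4$-cycle $C$, the following are equivalent: $B$ has a Pfaffian orientation; $B$ has no conformal cross over $C$; $B$ arises from planar braces by repeated trisums. In this case, all intermediate summands are Pfaffian braces, and they can be found in polynomial time.
\end{thm}

A Pfaffian brace contains no $K_{2,3}$, since the three $4$-cycles of $K_{2,3}$ would be conformal and cannot all be oddly oriented. We need Theorem~\ref{thm:brace} for societies.

\begin{lem}\label{lem:layout}
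A trim society has a layout if and only if it has no cross. A layout can be found in polynomial time.
\end{lem}
\begin{proof}
Given a layout, each shore meets at most one path of a linkage, and two paths cannot cross in a cell. So the paths can be traced by disjoint curves in the disc, and there is no cross.

Now let $S$ have no cross. Take a long prism, that is, two even cycles joined by rungs. This is a planar brace. Attach the terminals in order to pairwise non-adjacent vertices of its inner cycle, by an edge if the terminal is covered by $M$, and by identification otherwise. The result is matching covered because $S$ is trim. Each of its shores restricts to a shore of the prism, unless it contains all or none of the prism. We can thus contract disjoint shores, each with at most one prism vertex, to obtain a brace $B$.

Let $C$ be a $4$-cycle of the prism away from the terminals. A conformal cross over $C$ would lift to the uncontracted graph. Its subpaths in $S$ would form a linkage, and could hence be drawn disjointly in the inner face of the prism, which is impossible. So Theorem~\ref{thm:brace} applies to $B$.

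Suppose that $B$ is a trisum along a $4$-cycle with vertex set $Q$. Every vertex of $Q$ has a neighbor outside $Q$ in each summand. If $x\in Q$ were on the outer cycle of the prism, its three neighbors would lie in different summands. Then both neighbors of its rung partner on the inner cycle would be in $Q$, giving $Q$ three vertices of one color. So $Q$ avoids the outer cycle, and the prism lies in one summand. Moreover, $Q$ contains no uncontracted prism vertex, as such a vertex has at most one neighbor outside the prism.

Repeat this with the summand containing the prism, until a planar brace $B_0$ remains. Since there is no $K_{2,3}$, each gluing cycle stays within one summand in later steps, and the gluing cycles in $B_0$ do not cross. Each of them bounds a disc on the side away from the prism. For every maximal such disc, form a set $Y$ from the vertices inside it and from all summands glued to cycles in the closed disc, omitting the four boundary vertices.

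Restoring the edges of all gluing cycles gives a brace that arises from planar braces by trisums. It has no conformal cross over the boundary of the disc, so $Y$ is a cell. By the previous paragraphs, $Y$ contains no terminal and no neighbor of one. Everything outside the prism is drawn in its inner face, since no other face contains two of the attachment vertices.

It remains to remove terminals from contracted shores. Delete from such a shore the prism vertex, the terminals, and those neighbors of terminals that have the minority color. If two terminals share such a neighbor, then counting colors shows that nothing remains, and the shore was a path. Otherwise the rest is empty or a shore of $S$, and the deleted vertices form paths from it to the prism. In both cases we can redraw the deleted vertices without crossings. Removing the prism gives the layout.
\end{proof}

The first paragraph of this proof also shows that disjoint directed paths and cycles are traced by non-crossing curves wherever they pass through nodes. Finally, we use the following matchgates.

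\begin{fact}[\cite{Val08,CG}]\label{fact:gate}
Let $F:2^{\{1,2,3,4\}}\to\mathbb Q$ vanish on odd sets and on $\{1,3\},\{2,4\}$, and let
\begin{equation}\label{eq:mgi}
F(\emptyset)F(1234)=F(12)F(34)+F(14)F(23).
\end{equation}
Then we can construct a weighted plane graph $\Phi$ of constant size, not necessarily bipartite, with vertices $1,2,3,4$ in this order on its outer face and $\PerfMatch(\Phi-\sigma)=F(\sigma)$ for all $\sigma$.
\end{fact}

\section{Rerouting witnesses}\label{sec:reroute}

Disjoint paths in digraphs are hard to reroute. Here we may change the matching, and the rank is linear in each path. The next lemma combines these two freedoms, in the spirit of Pym's linkage theorem \cite{Pym}.

\begin{lem}\label{lem:legs}
Let $L$ be a witness of rank $r$ with matchings $M_1,M_2$, and let $M^*$ be a matching. Let $U$ be a set of terminals that are not ends of $L$ and at which the background differs from $M^*$. Suppose that, with respect to $M^*$, all of them are sources or all are sinks. Then there is a witness $L'$ of rank $r$, with matchings $M_1',M_2'\subseteq M_1\cup M_2\cup M^*$, such that:
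\begin{enumerate}
\item[(i)] Every end of $L'$ is in $U$ or is an end of $L$. At all other terminals, the background is unchanged.
\item[(ii)] If $u\in U$ is not an end of $L'$, then the component of $M_1'\sd M^*$ at $u$, its \emph{leg}, is a path from $u$ to another terminal that avoids $L'$.
\end{enumerate}
\end{lem}
\begin{proof}
By symmetry, let $U$ consist of sources. Suppose that the leg of $u\in U$ meets a path $P$ of the current witness, and let $R$ be the leg up to the first such vertex $x$. The last edge of $R$ is in $M^*$, so $x$ is black.

Split $P$ at $x$ into $P'$ and $P''$. For all other paths $Q$ of the witness, $P\cdot Q=(R+P')\cdot Q+(R+P'')\cdot Q$. Hence the determinant stays nonzero when $P$ is replaced by one of these two paths, say $R+P'$. Remove the background edges on $R$, and match the ordinary vertices of $P''-x$ along $P''$. This gives a new background.

With respect to the new background, $P''$ is directed away from the black vertex $x$, so its end is a sink. If this end is in $U$, the background thus differs from $M^*$ there. Hence (i) and the condition on the non-ends in $U$ are maintained.

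Count the ordinary vertices of the witness whose $M^*$-edge is not in the witness. The step removes $x$ from this count and adds no vertex, since $R$ contains the $M^*$-edges of its vertices. So the process terminates, and then (ii) holds.
\end{proof}

\begin{lem}\label{lem:local}
Let $\mathcal R$ be a set of disjoint directed paths between terminals, and let $K$ be the trace of a witness of rank $r$. Then there is a witness of rank $r$ whose trace lies in $K\cup\bigcup\mathcal R$, meets at most $12r$ paths of $\mathcal R$, and has at most $36r$ terminals.
\end{lem}
\begin{proof}
An edge is \emph{foreign} if it is neither in $M$ nor on a path of $\mathcal R$. Among the witnesses with trace in $K\cup\bigcup\mathcal R$, choose one with the fewest foreign edges in $M_1\cup M_2$. Call a path of $\mathcal R$ \emph{touched} if it contains an end of the witness or is incident with such a foreign edge. Reset the background to $M$ on untouched paths, and on chords of $M$ that are not in the witness.

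List one end of each touched path, and all terminals of the trace outside $\mathcal R$. It suffices to show that the list has at most $12r$ entries. Otherwise, more than $8r$ entries remain after we discard the ends of the witness and the paths containing them. Obtain $M^*$ from $M$ by switching along paths of $\mathcal R$ so that it differs from the background at all remaining entries. More than $4r$ of them are of the same kind, sources or sinks. Apply Lemma~\ref{lem:legs} to these.

The new witness uses the same foreign edges, by minimality, and some listed terminal $u$ has a leg that avoids it. This leg contains no foreign edge, as switching the background along it would remove that edge. So $u$ is on a path of $\mathcal R$, and the leg is this entire path. Then no foreign edge of the witness is incident with the path, contradicting that it was touched.
\end{proof}

A \emph{transaction} is a sequence of disjoint directed paths between terminals, none of them a chord, each with a \emph{top} end in some arc of the cyclic order and a \emph{bottom} end in the complementary arc. The top ends must appear in order, and either no two paths cross ($\tau=0$) or any two do ($\tau=1$).

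\begin{defn}
A \emph{fence} $F$ consists either of one directed path between terminals, or of two paths of a transaction. In the first case, it \emph{encloses} one of the two open arcs between its ends. In the second case, it encloses the terminals strictly between its top ends or strictly between its bottom ends.

A \emph{leap} of $F$ is a route that avoids $F$ and has exactly one enclosed end. The \emph{interior} of $F$ is the society formed by all routes that avoid $F$ and have two enclosed ends; if $\tau=1$, we reverse the order of its bottom terminals. The fence is \emph{flat} if it has no leap and its interior has no cross.
\end{defn}

Flatness can be tested by Lemma~\ref{lem:layout}. For a path $P$ in the interior of a fence with two paths, let $a(P)=1$ if $P$ joins top to bottom, and $a(P)=0$ otherwise. Two paths $P,Q$ of a linkage form a cross of the interior if and only if $P\cdot Q\ne\tau\,a(P)a(Q)$.

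\begin{lem}\label{lem:fence}
Let $K$ be the trace of a witness of rank $r$, and let $F_1,\dots,F_m$ be disjoint flat fences with $m>12r$. Then there are an index $t$ and a witness of rank $r$ with trace $K'\subseteq K\cup\bigcup_iF_i$ such that no directed walk avoiding $F_t$ joins $K'$ to a terminal enclosed by $F_t$, in either direction.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:local}, we may assume that $K$ avoids some $F_t$. By Fact~\ref{fact:euler}, each component of $K$ has either only enclosed terminals or none, and the former components lie in the interior. A path of the witness with both ends in one enclosed arc would cross no other path, so there is no such path.

A path of the witness that joins the two enclosed arcs crosses the other paths exactly as a path of $F_t$ would. By nonsingularity, there is at most one such path among the $P_i$ and one among the $Q_j$. Replace them by paths of $F_t$, and reset all enclosed components to $M$. A walk as in the statement would now extend through $K'$ to a leap.
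\end{proof}

If flat fences are scarce, a few vertices are to blame. The maximal set $B$ in the next proof plays the role of an important separator \cite{Marx}.

\begin{lem}\label{lem:apex}
For every $\rho$, there is a $\kappa$ with the following property. Let $S$ have rank at most $\rho$. If more than $\kappa$ fences, spanning disjoint intervals of one transaction, are not flat, then deleting some set $Z$ of at most $\kappa$ vertices lowers the rank.
\end{lem}
\begin{proof}
Let $r$ be the rank of $S$. First consider the fences without leaps. A route in the interior of one of them cannot meet another fence, since following that fence would give a leap. Hence their interiors are disjoint, as a common vertex would give a leap, too. Crosses $(P_i,Q_i)$ in $r+2$ of these interiors would therefore form one linkage. Its matrix $(P_i\cdot Q_j)$ would differ from the identity by a matrix of rank at most one, which is impossible. By symmetry, we may thus assume that many fences have a leap starting at an enclosed terminal.

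Let $c=76r+1$ and fix such a fence $F$. In $S-F$, add a vertex $s$ with edges to all enclosed sources, and call the non-enclosed sinks \emph{targets}. An \emph{exit} of a set $B$ is a vertex of $B$ that is a target or has an out-neighbor outside $B$. Choose a maximal set $B_F\ni s$ that has at most $c$ exits and in which every vertex is reachable from $s$.

If $B_F$ contains no target, then there are $c+1$ directed paths from $B_F$ to targets that are disjoint outside $B_F$. Otherwise, Menger's theorem would give a minimal separator of size at most $c$ outside $B_F$. Adding it to $B_F$, along with all vertices reachable before it, would contradict maximality.

The exits of one fence meet at most $c$ other fences. If $\kappa$ is large, we can therefore select $48r+1$ fences such that the set $Z$ of all their exits other than $s$ avoids all of them.

Suppose that $S-Z$ has a witness $L$ of rank $r$. By Lemma~\ref{lem:local}, we may assume that its trace $K$ has at most $36r$ terminals and that, for some selected $F$, it avoids $F$ and all terminals enclosed by $F$. Then $K$ avoids $B_F$, because each vertex of $K$ reaches a target within $S-Z$.

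We claim that $S$ has a linkage avoiding $F$ that consists of a witness of rank $r$ without enclosed ends and a path $P$ with exactly one enclosed end. If $B_F$ contains a target, we take $L$ and a path within $B_F$.

Otherwise, form a society from $K$ and the $c+1$ paths, giving each path a new terminal in place of its start in $B_F$. (A path from $s$ starts at its enclosed source instead.) Let $M^*$ arise from $M$ by switching along these paths, and let $U$ be the set of their last vertices that are not in $K$. Lemma~\ref{lem:legs} gives a witness $L'$ and at least $c+1-40r>36r$ disjoint legs avoiding it. The legs end at terminals of $K$ or at starts of the paths, so one of them ends at a start. Extend it through $B_F$ to an enclosed source. The background of $L'$ agrees with $M$ at all starts, so it extends by $M$ to $S$. This proves the claim.

Add the two paths of $F$ to the linkage as columns and $P$ as a row. The sum of the two new columns is nonzero exactly in row $P$. So $S$ has rank more than $r$, a contradiction.
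\end{proof}

Deleting further vertices does not increase the rank. We may therefore assume that $Z$ contains the neighbor of each of its terminals.

\section{The structure theorem}\label{sec:structure}

\begin{thm}\label{thm:structure}
There are bounded numbers $p$ and $g$ such that, for every $q$, there is a planar matching covered graph $W$ of maximum degree three, with distinguished subgraphs of treewidth more than $q$ called \emph{cores}, for which the following holds.

Given a graph $G$ that excludes $H$ as a matching minor and a conformal bisubdivision of $W$ in $G$, we can find in polynomial time a set $T$ of porosity at most $p$ and a network of $G-T$ drawn without crossings on a surface of Euler genus at most $g$. The set $T$ and every node are each disjoint from some core.
\end{thm}

We identify $W$ with its bisubdivision, and fix a perfect matching $M$ of $G$ that extends the one constructed for $W$ below.

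\subsection{Cores}

Let $O$ be a plane graph with a perfect matching and a cyclic sequence of dangling edges on its outer face. Suppose that a bisubdivision of $O$ lies in $G$ and is matched by $M$ accordingly. The society $G_O$ consists of $G-V(O)$ and the dangling edges, whose ends in $O$ become the terminals.

\begin{lem}\label{lem:core}
There is a bounded $\rho$ such that, for every $q$ and every cyclic sequence of directions for the dangling edges, there is a strongly connected such graph $O$, of maximum degree three and treewidth more than $q$, for which $G_O$ has rank at most $\rho$ whenever $G$ excludes $H$.
\end{lem}
\begin{proof}
Let $H$ have $h$ crossings, and consider a witness of very large rank in any society. A binary matrix with sufficiently many distinct rows contains, up to permutations, a large identity matrix, its complement, or a large triangular matrix with all ones in its triangle \cite{DOOV}. Cut the cyclic order open and apply Ramsey's theorem. We obtain many pairs $(P_i,Q_i)$ such that $P_i\cdot Q_j$ is not constant and any two pairs have their eight ends in the same relative order.

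After dropping the first and last pair, the ends fall into at most four disjoint arcs. In each arc, the pairs appear one after another, in increasing or decreasing order of $i$. Some arc $\beta$ contains ends of both $P_i$ and $Q_i$, since $P_i\cdot Q_j$ is not constant.

We now join ends in other arcs by disjoint curves outside the society, so as to obtain $h$ crossing pairs whose quadruples of ends are consecutive in one arc.
\begin{itemize}
\item Suppose that $P_i$ has both ends in one arc; the case of $Q_i$ is symmetric. Then $P_i\cdot Q_j=0$ for $i\neq j$, so $Q_i$ crosses $P_i$. If its second end lies in another arc, we join it there to $Q_{i+1}$.
\item Suppose that $P_i$ and $Q_i$ lead from $\beta$ to two different arcs. Join $P_i$ to $P_{i+1}$ and $Q_i$ to $Q_{i+1}$ in those arcs.
\item Suppose that both lead from $\beta$ to the same arc $\beta'$. Then $P_i\cdot Q_j$ has one value for all $i\ne j$ and the other value for $i=j$. Thus $P_i,Q_i,P_{i+1},P_{i+2}$ can be numbered so that they appear as $1,2,3,4$ along $\beta$ and as $2,1,3,4$ along $\beta'$. Join $1$ to $3$ and $2$ to $4$ in $\beta'$.
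\end{itemize}
We use disjoint ranges of indices for the $h$ pairs. This fixes $\rho$.

Since $H$ is outer-crossing, the rest of $H$ can be drawn outside the society without crossings, with these pairs as its crossings. Subdivide the new edges as the colors require. We get a bisubdivision of $H$. Move the unused paths of the witness into the background, and add an isolated vertex with a dangling edge for each terminal that the background covers.

The part outside the society is a plane graph with dangling edges, which we call a \emph{pattern}. It has a matching that covers all its vertices and may use dangling edges. Its imbalance is zero, like that of $G-V(O)$. For a given sequence of terminals, finitely many patterns cover all cases. It now suffices that $O$ contains a conformal bisubdivision of each pattern with the same dangling edges, for then $G$ contains a conformal bisubdivision of $H$.

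Consider one pattern. Its matching uses equally many dangling edges at black and at white vertices. While there are any, join two such vertices of opposite colors by a new edge, uncross, and switch the matching along the resulting alternating path. This yields a plane graph that has a perfect matching and contains a conformal bisubdivision of the pattern.

Superimpose these graphs for all patterns, merging dangling edges at the same position through a new matching edge. Add a large grid and further edges that make the graph strongly connected. Then uncross, and split vertices into trees to get maximum degree three.
\end{proof}

From now on, $\rho$ and $\kappa$ are as in Lemmas~\ref{lem:core} and \ref{lem:apex}, and $m=12\rho+21$.

\subsection{Cutting and deleting}

We maintain a set $T$ and a trim society $S$ of rank at most $\rho$, which occupies a disc on the sphere. The ordinary vertices of $S$ are contracted shores of $G-T$. The rest of $G-T$ is divided into nodes, drawn without crossings outside the disc. Each terminal marks a link entering the disc. We use two operations.

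\emph{Cutting.} Suppose that part of $S$ has a layout. Call a node of this layout \emph{complete} if all edges of $S$ at its vertices belong to that part. Let $\Delta$ be a disc in the layout that contains every cell adjacent to one of its shores, and suppose that all nodes in or adjacent to $\Delta$ are complete. Contract the shores adjacent to $\Delta$ and move the contents of $\Delta$ to the outside. Every link that crosses the boundary of $\Delta$ becomes a single edge, which is in $M$ if the link meets $M$, and it receives a terminal at each crossing point.

\emph{Deleting} a set $Z$. Its ordinary vertices are moved to $T$. Its chords are set aside, and we add a handle for each of them at the end.

After either operation, we restore trimness. Ordinary vertices that lie on no route and are not matched to a terminal are moved to $T$. Those that are matched to a terminal then have no other edge, and we move them outside as leaves.

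After cutting, nothing is moved to $T$, because routes break into routes. After deleting, the vertices moved in this way form two one-sided sets of imbalance zero: those that reach no terminal, and the others. By Lemma~\ref{lem:por}(b), a bounded number of deletions of bounded size therefore keeps the porosity of $T$ bounded.

\subsection{Opening a hole}

\begin{lem}\label{lem:open}
For every $q$ there is a graph $W$ as in Theorem~\ref{thm:structure} such that we can compute an initial pair $T,S$. The porosity of $T$ is bounded independently of $q$. One core avoids $T$ and $S$, and another avoids all outside nodes.
\end{lem}
\begin{proof}
\emph{The graph $W$.} Take many cores $O_a$ from Lemma~\ref{lem:core}. Through each, draw a thin annulus of many concentric directed paths that leave $O_a$ and return to it. They form a transaction of $G_a:=G_{O_a}$. Let any two annuli cross like two overlapping circles, with no core inside or on another annulus and no triple crossings. Group the paths of each annulus into \emph{blocks} of nine. A block has five middle paths, a fence $F_1$ around them, and a fence $F_2$ around $F_1$.

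For any two blocks of different annuli, place a \emph{blob} at one of their crossings. It consists of a further core, concentric directed \emph{rings} $C_1,\dots,C_{m+50}$ around this core, and $8m+100$ \emph{spokes} between the core and the last ring, directed alternately outwards and inwards. Each ring crosses the ten middle paths of the two blocks. These paths miss the core of the blob, and all other paths of the annuli miss the blob. Uncross this drawing, and split vertices where necessary, to obtain $W$.

\emph{Flat blocks.} Apply Lemma~\ref{lem:apex} to $G_a$ at most $\rho$ times. This gives a set $Z_a$ of at most $\rho\kappa$ vertices such that all but boundedly many blocks are \emph{good}: They avoid $Z_a$, and their two fences are flat in $G_a-Z_a$. We find $Z_a$ by brute force.

As there are many cores, some $a\neq a'$ satisfy $Z_a\cap V(O_{a'})=Z_{a'}\cap V(O_a)=\emptyset$. Let $Z=Z_a\cup Z_{a'}$. Choose good blocks of $a$ and $a'$, with fences $F_1,F_2$ and $F_1',F_2'$, such that both blocks and their blob avoid $Z$. We can also ensure that a \emph{spare} path of $a'$ further outside avoids $Z$.

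Let $T$ be the complement of the strong component of $G-Z$ that contains the blob. It consists of $Z$ and two one-sided sets of imbalance zero, so its porosity is bounded. Let $S_2$ be the interior of $F_2$ in $G_a-Z$. It contains the blob and has a layout.

Every ring meets five disjoint routes, so no ring is contained in a cell and its four shores, or in a single shore. The rings and spokes are thus traced by curves that form a cylindrical grid, where a ring and a spoke either meet or pass through a common cell. Such a grid has a unique planar embedding. Hence the rings are nested in order, and the spokes cross them in their given cyclic order. The core of the blob is inside $C_{10}$ and the terminals are outside $C_{m+40}$. Each node is traversed by at most two rings and at most two spokes.

\emph{All nodes inside or on $C_{m+30}$ are complete in $G-T$.} Since $F_1$ has no leap, the following holds:
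\begin{itemize}
\item[$(*)$] A directed walk in $G_a-Z$ from the blob to the blob or to $F_1$, with no inner vertex on $F_1$, lies in $S_2$.
\end{itemize}
Let $J=F_1\cup F_1'\cup O_{a'}$. Every vertex of $J$ reaches $F_1$ within $W-Z$ while avoiding the blob and $O_a$.

Let $u$ be in one of the nodes in question. Take a walk in $S_2$ from a terminal to $u$, and let $P$ be its part after the last visit to $C_{m+35}$. Then $P$ avoids $J$. Otherwise we could continue from its first vertex in $J$ to $F_1$ and on to a terminal, inside $S_2$ by $(*)$, and would cross $C_{m+40}$ without meeting it.

Now let $e$ be an edge of $G-T$ leaving $u$. Extend $P$ by $e$, and onwards until it meets the blob, $J$ or $O_a$. In the first two cases, $e$ is in $S_2$ by $(*)$. In the third case, continue through $O_a$, along $F_1$ to the spare path, and along that path to a terminal of $G_{a'}$. Together with a walk from an enclosed terminal of $F_1'$ into the blob, this gives a leap of $F_1'$, which is impossible. Edges entering $u$ are symmetric.

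\emph{The hole.} Let $\Delta$ be the disc bounded by $C_{10}$, enlarged to contain the nodes on $C_{10}$ and then all adjacent cells. Cut $\Delta$ out of $G-T$ and let $S$ be the resulting society. The core $O$ of the blob avoids $T$ and $S$, while $O_a$ avoids all outside nodes. It remains to bound the rank of $S$.

Take two groups of $4m$ consecutive spokes, separated by $50$ spokes on either side. For each group, choose $m$ disjoint nested directed paths. The $t$-th path leaves $O$ on a spoke of the group, follows $C_{20+t}$ the long way around, and returns on a spoke of the group. Its middle part, between two consecutive visits to $\Delta$, is a fence of $S$, and we call the other two parts its \emph{feet}.

Such a fence encloses the terminals in the bounded region that it forms with $\Delta$. This region consists of complete nodes of the layout, so the fence is flat. Every terminal is enclosed by all fences of the first group or by all fences of the second. The feet of the second group, where they run outside $\Delta$, lie in the region of each fence of the first group.

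Suppose that $S$ has a witness of rank $\rho+1$. Apply Lemma~\ref{lem:fence} with the first group. The new trace avoids the feet of the second group, and all its terminals are enclosed by all fences of the second group. Apply Lemma~\ref{lem:fence} again, with the second group. Now the trace still avoids those feet, and its only terminals are ends of fences of the second group. Lift it through the contracted shores and extend it along the feet. The feet keep their cyclic order, so we obtain a witness of rank $\rho+1$ in $G_O$. This contradicts Lemma~\ref{lem:core}.
\end{proof}

\subsection{Enlarging the hole}

Let $n_0=(2m+1)(m\kappa+1)$.

\begin{lem}\label{lem:peel}
Given a transaction of $n_0$ paths in $S$, either deleting at most $\kappa$ vertices lowers the rank, or we can find in polynomial time a cutting step that reduces the number of ordinary vertices and does not increase the rank.
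\end{lem}
\begin{proof}
Divide the transaction into blocks $R_{-m},\dots,R_m$, and let $F_t=\{R_{-t},R_t\}$. By Lemma~\ref{lem:apex}, applied for each $t$, we may assume that $F_1,\dots,F_m$ are all flat in some block. Let $S_t$ be the interior of $F_t$. A route in $S_t$ cannot meet $F_{t+1}$, as $F_t$ has no leap. So $S_t\subseteq S_{t+1}$. The \emph{level} of a vertex is the least $t$ for which it lies in $S_t$. For $t<m$ we have:
\begin{itemize}
\item[$(**)$] A directed walk that starts or ends in $S_t$ and has no inner vertex on $F_t$ lies in $S_{t+1}$.
\end{itemize}
To see this, continue the walk to a terminal, following $F_t$ as soon as it is met, and use that $F_t$ has no leap. In particular, the levels of adjacent vertices differ by at most one.

Next, every vertex $u$ of level $t$ lies on a route whose vertices all have level $t-1$ or $t$. This is clear on $R_j$, whose vertices have level $|j|+1$. Otherwise, take a route through $u$ in $S_t$, keep its maximal segment around $u$ with no inner vertex on any $R_j$, and complete the segment along the paths on which it ends. By $(**)$, a vertex of level at most $t-2$ on the segment would put $u$ into $S_{t-1}$.

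Take a layout of $S_m$. Let $z$ be the top end of $R_0$ and let $X$ be the shore adjacent to $z$. A shore is connected and does not meet two disjoint routes, since every route through it uses its unique leaving edge in $M$. Likewise, a cell together with its four shores is connected and does not meet five disjoint routes. By the previous paragraph, the levels differ by at most one within the former set and by at most seven within the latter.

Hence $X$, its adjacent shores, and its adjacent cells with their shores all lie in $S_8$. They are complete by $(**)$. Cut out a thin disc that starts at $z$ and contains $X$ and its adjacent cells. The new terminals take the place of $z$ in the cyclic order. Let $S'$ be the result.

The fences $F_9,\dots,F_m$ are still flat in $S'$. Indeed, a route from or to a new terminal extends within $S_8$ to a route of $S$ with an enclosed end, so there are no leaps. The interiors are parts of the remaining layout, so they have no crosses. Let $r\le\rho$ be the rank of $S$. If $S'$ had a witness of rank $r+1$, Lemma~\ref{lem:fence} would give one whose trace avoids all new terminals and all newly contracted shores. This would be a witness in $S$.
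\end{proof}

\subsection{Closing the surface}

Let $S^\circ$ denote $S$ without its chords.

\begin{lem}\label{lem:close}
If $S$ has no transaction of $n_0$ paths, then we can delete a bounded set so that every remaining cross consists of two chords.
\end{lem}
\begin{proof}
By the Erd\H{o}s--Szekeres theorem, $S^\circ$ has fewer than $n_0^2$ disjoint routes from any arc $I$ to its complement, and likewise in reverse. By Menger's theorem, some set $Z_I$ of at most $d$ vertices meets all routes of $S^\circ$ with exactly one end in $I$, where $d$ is bounded.

Call a cross \emph{bad for $I$} if it has a path that is not a chord, and all such paths have both ends in $I$. Let $\theta(I)$ be the least number of vertices whose deletion destroys all crosses that are bad for $I$. Adding one terminal to $I$ increases $\theta(I)$ by at most three. Let $k=3(\rho+1)$. Going around the cyclic order, greedily choose minimal consecutive arcs $I_1,I_2,\dots$ with $\theta(I_j)>kd$.

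If fewer than $k$ arcs are found, let the remaining terminals form one more arc. Delete all sets $Z_{I_j}$, and $\theta(I_j)\le kd+3$ further vertices for each arc. By Fact~\ref{fact:euler}, every remaining cross other than a pair of chords would be bad for one of the arcs. So there is no such cross.

If $k$ arcs are found, delete $Z_{I_1},\dots,Z_{I_k}$. Each $I_j$ still has a bad cross $(P_j,Q_j)$, where $P_j$ is not a chord. Apart from $Q_j$, we may assume that its trace has terminals only in $I_j$. These traces are disjoint outside chords, since a common vertex would give a route between different arcs. So all the paths form one linkage.

The matrix $(P_i\cdot Q_j)$ has ones on the diagonal. Each column has at most one further one, which can only arise if $Q_j$ is a chord with an end in another arc. Such a matrix has a principal identity submatrix of size $k/3>\rho$, a contradiction.
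\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Start with Lemma~\ref{lem:open}. As long as we find a transaction of $n_0$ paths, by a flow computation for each arc, apply Lemma~\ref{lem:peel}. At most $\rho$ of these steps are deletions, and there are at most $|V(G)|$ cutting steps. Then apply Lemma~\ref{lem:close}. At each of the at most $\rho+1$ deletions, the algorithm tries all sets of the permitted size. It accepts a run if $S^\circ$ ends up with a layout and no chord separates two terminals of one component of $S^\circ$. Some run is accepted, because a trim component with terminals on both sides of a chord has a route that crosses this chord.

Regard the outside of $S$ as a disc and attach one band for each chord. The Euler genus of the resulting surface is the $\mathbb F_2$-rank of the matrix $(Q\cdot Q')$ over all chords, where a diagonal entry is one if and only if the band is twisted \cite{Moh}.

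Let $A,A'$ be disjoint sets of chords that index a largest nonsingular submatrix, so $|A|\le\rho$. For distinct chords $Q,Q'\notin A\cup A'$, maximality gives
\[
Q\cdot Q'=(Q\cdot A')\,(A\cdot A')^{-1}\,(A\cdot Q').
\]
Use this formula for the diagonal as well. Then the whole matrix has rank at most $5\rho$.

For each component of $S^\circ$, add untwisted bands that join its terminals cyclically. They cross nothing and hence leave the rank unchanged. They bound a disc, into which we draw the layout of the component. Finally, add the handles for the chords that were set aside. The genus is bounded, and so is the porosity of $T$. The statement on cores follows from Lemma~\ref{lem:open}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:alg}

We write $f(A)=\PerfMatch(G[A])$. Let $G_w$ be a spanning subgraph of $G$ that contains all edges of nonzero weight. Call $A$ \emph{usable} if both $G_w[A]$ and $G_w-A$ have perfect matchings.

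\begin{lem}\label{lem:eval}
Given $T$ and a network as in Theorem~\ref{thm:structure}, we can compute $\PerfMatch(G)$ in polynomial time from values $f(A)$, where each $A$ is usable, has porosity bounded in terms of $p$, and is disjoint from some core.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:por}(b), all shores have bounded porosity, and hence so do all cells. Guess the edges of a perfect matching in three rounds: first those leaving $T$; then those leaving the shores that contain an end of a guessed edge; then those leaving the cells that contain an end of a guessed edge. There are polynomially many guesses, and we keep those that extend to a perfect matching of $G_w$.

A shore not treated in the second round is left by exactly one edge. So for $T$, and for every node that contains an end of a guessed edge, all leaving edges are now known. Each of these sets contributes a factor $f(A)$, where $A$ is the set minus the ends of guessed edges. Remove them.

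Each remaining shore $X$ is left exactly once. Multiply the weight of every edge leaving $X$ at $u$ by $f(X-u)$. Give each link between shores the sum of the new weights of its edges. For a cell $Y$ and a set $\sigma$ of its ports, let $F_Y(\sigma)$ be the sum, over all choices of one edge from each port in $\sigma$ with distinct ends in $Y$, of the product of their new weights and $f(Y-\text{ends})$. It remains to sum, over all \emph{configurations} of links that meet every shore exactly once, the product of the link weights and cell values.

The function $F_Y$ satisfies \eqref{eq:mgi}, by the argument of Kuo \cite{Kuo}. Superimpose a matching counted by $F_Y(\emptyset)$ and one counted by $F_Y(1234)$. They form two paths, which do not join opposite ports, and switching along the path at port $1$ is a weight-preserving bijection to the pairs counted on the right-hand side. Replace each cell by a matchgate from Fact~\ref{fact:gate} and each shore by a vertex. This gives a graph of bounded genus, to which we apply \cite{GL,Tes}.

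We must still avoid values of sets that are not usable. If $G_w[A]$ has no perfect matching, then $f(A)=0$. Call a term of a link weight or cell value \emph{feasible} if its edges lie in $G_w$ and none of its factors vanishes for this reason. Choosing feasible terms throughout a configuration yields a perfect matching of $G_w$, so all sets in these terms are usable.

Thus, if some entry has a feasible term with a non-usable set, then every configuration using this entry also uses an entry without feasible terms, whose value is zero. We may therefore assign arbitrary values to all such entries. We choose them so that \eqref{eq:mgi} holds. The true values show that a solution exists, and it is easy to find one, as each unknown occurs in only one monomial.
\end{proof}

Let $q$ bound the porosities in Lemma~\ref{lem:eval}. Take $W$ from Theorem~\ref{thm:structure} with cores of treewidth more than $4q+4$, and take $k$ from Theorem~\ref{thm:wall}. The bounded number $s$ is fixed below. A \emph{part} is an elementary component of $G-V(N)$, where $N$ is a set of at most $s$ edges of some perfect matching. There are polynomially many parts.

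We compute $f(X)$ for all parts $X$ in order of size, following the scheme of directed tree-decompositions \cite{JRST}. The elementary components of $G$ are parts, so this gives $\PerfMatch(G)$.

To process $X$, sum over the edge that matches one fixed vertex of $X$. This expresses $f(X)$ through values $f(Y)$, where $Y\subsetneq X$ is an elementary component of $G-V(N)$ and $|N|\le s+1$. We may assume that $|N|=s+1$. Let $M\supseteq N$ be a perfect matching, and let $G_w$ consist of $M$ and the edges of $G[Y]$. Temporarily give weight $1$ to the edges of $M$ outside $Y$, and weight $0$ to the edges outside $G_w$. Then $f(Y)=\PerfMatch(G)$.

Call a set \emph{light} if it meets at most half of the edges of $N$. We first reduce $\PerfMatch(G)$ to values of usable light sets of bounded porosity.
\begin{itemize}
\item Suppose that for some $Z\subseteq M$ with $|Z|\le k$, no elementary component of $G-V(Z)$ contains more than half of $N$. Order these components topologically and divide them into three light intervals. Initial segments of this order are one-sided with imbalance zero, so the intervals have porosity $\mathcal O(k)$. Guess all matching edges that meet $V(Z)$ or leave an interval, keeping the guesses that extend in $G_w$. Each guess leaves three usable light sets.
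\item Otherwise, apply Theorem~\ref{thm:wall}, Theorem~\ref{thm:structure} and Lemma~\ref{lem:eval}. Let $A$ be one of the resulting sets, and let $Z$ be the set of edges of $M$ with positive cost in Lemma~\ref{lem:por}(a). Then $|Z|\le q$. Perfect matchings containing $Z$ have no other edge of positive cost, so each elementary component of $G-V(Z)$ lies inside $A$ or avoids it. The component $\Gamma_Z$ meets a core that is disjoint from $A$, so it avoids $A$. Hence $A$ is light.
\end{itemize}
Let $p'$ bound the porosities in both cases, and set $s=2p'+1$. Note that $p'$ does not depend on $s$.

It remains to compute $f(A)=f(A\cap Y)$ for a usable light set $A$. Take costs from Lemma~\ref{lem:por}(a), and group the perfect matchings of $G[A\cap Y]$ by their sets $N_A$ of edges with positive cost. There are polynomially many groups. For each, extend one of its members to a perfect matching $M'$ of $G_w$ that avoids $\delta(A)$. All perfect matchings have equal cost, so the group contributes the weight of $N_A$ times the product of $f(\Gamma)$ over the elementary components $\Gamma$ of $G[A\cap Y]-V(N_A)$.

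Let $N'$ consist of the edges of $M'$ with positive cost and the edges of $N$ inside $A$. Then $N'\subseteq M'$ and $|N'|\le p'+(s+1)/2\le s$. An $M'$-alternating cycle of $G-V(N')$ that meets $\Gamma$ uses no edge of positive cost, so it stays in $A$. It therefore avoids $N$, and so it stays in $Y$. Hence $\Gamma$ is an elementary component of $G-V(N')$. It is a part smaller than $X$, and $f(\Gamma)$ is known.

Each part takes polynomial time, and all stored values are sums over perfect matchings of subgraphs of $G$, so they have polynomial size. This proves Theorem~\ref{thm:main}. \qed

\section{Proof of Theorem~\ref{thm:dich}}\label{sec:hard}

The first statement follows from Theorem~\ref{thm:main}. For the second, we show hardness on outer-crossing graphs under Turing reductions. The argument is that of Curticapean and Xia \cite{CX}, whose bipartite version appears in \cite{GTW}. We include it for completeness.

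Draw an arbitrary bipartite graph with a perfect matching in the plane. Pull each crossing to the outer face along a curve, dragging its four half-edges in parallel. Every strand met on the way crosses both dragged edges twice. So any two edges, and any edge with itself, acquire an even number of new crossings.

Replace each new crossing by a plane acyclic digraph with two entries and two exits whose matrix of path weights is
\[
\begin{pmatrix}1&1\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\-1&1\end{pmatrix}
\begin{pmatrix}1&1\\0&1\end{pmatrix}
\begin{pmatrix}-1&0\\0&1\end{pmatrix}
=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
Here the original edges are directed from black to white, and each vertex of the digraph is split into a matching edge. By the Lindstr\"om--Gessel--Viennot lemma, this gadget acts as a crossing that contributes $-1$ if both strands are used and $1$ otherwise. These signs cancel in pairs. We thus obtain an outer-crossing graph with the same value of $\PerfMatch$, in which the weight $-1$ occurs only on uncrossed edges.

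Replace $-1$ by a positive integer $x$, simulated by $x$ parallel paths of length three. The resulting unweighted graphs are outer-crossing, and their numbers of perfect matchings are the values of a polynomial in $x$. Interpolation recovers its value at $-1$, so hardness follows from \cite{Val79}. \qed

\section{Conclusions and future work}

Among classes closed under matching minors, a ring of crossings around one face is the only source of $\sharpP$-hardness for the permanent. The exponent of our algorithm depends on $H$, and we made no attempt to keep it small. It would be interesting to know for which excluded matching minors it can be made an absolute constant. The case of non-bipartite graphs also remains open. We used the two colors in Lemma~\ref{lem:legs} and in both structural black-boxes, and we know of no substitute for Theorem~\ref{thm:brace} in that setting.

\end{document}
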